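# Superrigid box spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Delabie and Khukhro proved that a box space of a finitely presented group coarsely determines the abstract isomorphism types of its defining subgroups. We strengthen this to a complete invariant, under weaker hypotheses. Our main result goes further: free groups, hyperbolic surface groups and many other hyperbolic groups have box spaces that are *superrigid*. Every coarse equivalence from any box space onto one of these is induced by finitely many homomorphisms of the ambient groups. We deduce that full box spaces classify these groups up to isomorphism. In particular, free groups of different ranks have inequivalent full box spaces.

## 1. Introduction

The groups $G,H$ are infinite and finitely generated, with left-invariant word metrics. For $N\le G$, give $N\backslash G$ its Schreier graph metric and put
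$$\operatorname{sys}(N)=\inf\{d(x,nx):x\in G,\ 1\ne n\in N\}.$$
For finite-index subgroups $N_i$ with $\operatorname{sys}(N_i)\to\infty$, the *box space* $\Box_{(N_i)}G$ is $\bigsqcup_i N_i\backslash G$. The distance between two components is the sum of their diameters. The main case is a *filtration*: a nested sequence of finite-index normal subgroups with trivial intersection. The *full box space* $\Box_fG$ has one component for each finite-index normal subgroup. An *almost permutation* is a bijection between cofinite subsets of $\mathbb N$.

### Previous results

Groups with coarsely equivalent box spaces are quasi-isometric (Khukhro–Valette [KV]) and uniformly measure equivalent (Das [Da]). The strongest general rigidity theorem for box spaces that I know is the following.

**Theorem (Delabie–Khukhro [DK]).** *Let $G$ be finitely presented, and let $(N_i)$, $(M_i)$ be filtrations of $G$, $H$ with coarsely equivalent box spaces. Then $N_i\cong M_{\sigma(i)}$ for some almost permutation $\sigma$.*

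For strictly decreasing filtrations, $\sigma$ has bounded displacement [KV]. The method was later extended to warped cones over manifolds by Vigolo [Vi] and Fisher–Nguyen–van Limbeek [FNvL]. The latter authors recover the action up to commensuration, under suitable hypotheses.

For box spaces, the theorem does not say how $N_i$ sits inside $G$. For a free group it records only the indices $[G:N_i]$.

Delabie [De] proved that $\Box_fF_d$ and $\Box_fF_k$ are inequivalent when $d\ge 8k+10$, and suggested that this holds whenever $d\neq k$. He also asked whether every box space of $F_d$ is equivalent to a box space of $F_k$. A comparison of ranks in [DK] answers this negatively when $d-1$ and $k-1$ are coprime and greater than $1$.

### New results

For $L\ge1$, an *$L$-equivalence* $X\to Y$ is a pair of $L$-Lipschitz maps $f:X\to Y$, $f':Y\to X$ such that $f'f$ and $ff'$ move points by at most $L$. We often denote it just by $f$. An $L$-equivalence $G\to H$ *realises* an isomorphism $\alpha:N\to M$ of subgroups if
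$$f(nx)=\alpha(n)f(x),\qquad f'(my)=\alpha^{-1}(m)f'(y)\qquad(n\in N,\ m\in M).$$

**Theorem A.** *Let $N_i\le G$ and $M_i\le H$ be finite-index subgroups, not necessarily normal or nested, whose systoles tend to infinity. Assume that either*

1. *$G$ is finitely presented, or*
2. *$G$ is of type $FP_2$, and for large $i$ neither $N_i$ nor $M_i$ has a nontrivial perfect subgroup.*

*Then the box spaces are coarsely equivalent if and only if, for some $L$ and some almost permutation $\sigma$, there are isomorphisms $N_i\to M_{\sigma(i)}$ realised by $L$-equivalences $G\to H$.*

This contains the Delabie–Khukhro theorem. Case 2 covers all residually solvable groups of type $FP_2$, including the infinitely presented examples of [BB]. The proof is a short covering argument.

The main result replaces the varying isomorphisms of Theorem A by homomorphisms defined on the whole group.

**Definition.** A filtration $(N_i)$ of $G$ is *superrigid* if the following holds for every finitely generated $H$, every filtration $(M_i)$ of $H$, and every coarse equivalence $\Phi:\Box_{(M_i)}H\to\Box_{(N_i)}G$. There are a constant $C$, an almost permutation $\sigma$, and a **finite** set $\Theta$ of homomorphisms $H\to G$ with finite kernel and finite-index image, such that for every large $i$:

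- some $\theta_i\in\Theta$ maps $M_{\sigma(i)}$ isomorphically onto $N_i$;
- for some $g_i\in G$, the restriction of $\Phi$ to $H/M_{\sigma(i)}$ is within $C$ of the map $hM_{\sigma(i)}\mapsto g_i\theta_i(h)N_i$.

Conversely, such data always define a coarse equivalence.

Let $\mathcal V$ be the class of non-elementary, virtually compact special hyperbolic groups with no nontrivial finite normal subgroup. It contains the nonabelian free groups and the fundamental groups of closed hyperbolic surfaces and $3$-manifolds [Ag, Wi]. It is closed under passing to finite-index subgroups, and its members are residually finite.

**Theorem B.** *Let $G\in\mathcal V$.*

1. *For every filtration $(N_i^0)$ of $G$ there is a superrigid filtration $(N_i)$ with $N_i\le N_i^0$.*
2. *A Baire-generic strictly decreasing filtration $(N_i)$ of $G$ has the following property. A finitely generated residually finite group $H$ has a box space coarsely equivalent to $\Box_{(N_i)}G$ if and only if there is a homomorphism $H\to G$ with finite kernel and finite-index image.*

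**Corollary C.** *Let $d\ge2$.*

1. *Some box space of $F_d$ is coarsely equivalent to a box space of $F_k$, $k\geq 2$, exactly when $d-1$ divides $k-1$. Thus Delabie's question has a negative answer for all $k<d$.*
2. *There is a continuum of filtrations of $F_d$ with pairwise inequivalent box spaces, such that the isomorphism types of both $N_i$ and $F_d/N_i$ depend only on $i$.*

**Theorem D.** *Let $G\in\mathcal V$, let $H$ be finitely generated and residually finite, and suppose that $\Box_fH$ and $\Box_fG$ are coarsely equivalent. Then $H$ surjects onto $G$. If $H\in\mathcal V$, or if $\operatorname{Out}(G)$ is finite, then $H\cong G$.*

So $\Box_fF_d$ and $\Box_fF_k$ are equivalent only when $d=k$. Also, the full box space determines a closed hyperbolic $3$-manifold group among all finitely generated residually finite groups.

Some restriction on the filtration in Theorem B is necessary: Section 7 gives a filtration of $F_4$ that is not superrigid. We do not decide whether congruence filtrations are superrigid.

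**Method and credit.** We construct finite quotients whose only short relations are consequences of one large power $w^m$. A quasi-isometry of such a quotient must preserve the axes of the conjugates of $w$. We choose $w$ so that only translations can do this. The idea of pattern rigidity comes from Schwartz [Sc] and, for free groups, Cashen–Macura [CM]. Lemma 3.1 is an explicit instance of Bonahon's approximation of geodesic currents [Bo]. Lemma 3.2 is a boundary analogue of the fact that commensurating automorphisms are inner [MO].

## 2. Proof of Theorem A

The first lemma is essentially from [KV].

**Lemma 2.1.**

(a) *A coarse equivalence of box spaces, or of full box spaces, restricts for some $L$ to $L$-equivalences along a bijection between cofinite sets of components. Conversely, any such family of $L$-equivalences extends to a coarse equivalence.*

(b) *Let $X_i\to Y_i$ be $L$-equivalences of graphs. Suppose that for each $r$ and all large $i$, the pointed $r$-balls of $X_i$ and $Y_i$ are isometric to those of $G$ and $H$ respectively. Then $G$ and $H$ are quasi-isometric.*

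*Proof.* (a) Choose $L$ so that the map and a coarse inverse send adjacent vertices to points at distance at most $L$, and both composites move points by at most $L$. Both maps are finite-to-one, and almost every component is at distance greater than $L$ from all the others. So almost every component is sent into a single component, which is sent back into it. For the converse, note that $L$-equivalences distort diameters at most affinely.

(b) Identify larger and larger balls around corresponding base points with balls of $G$ and $H$. A diagonal subsequence converges to an $L$-equivalence $G\to H$. ∎

**Lemma 2.2.** *Write $G=\Gamma/P$ and $H=\Lambda/Q$, where $\Gamma,\Lambda$ are presented on the given generators by relators of length at most $k$, with $k\geq2$. Let $N\le G$ and $M\le H$ have systoles greater than $kL+(L+1)^2$. Suppose that all homomorphisms $P\to M$ and $Q\to N$ are trivial. Then every $L$-equivalence $(\bar f,\bar f'):N\backslash G\to M\backslash H$ lifts to an $L$-equivalence $G\to H$ realising an isomorphism $N\to M$.*

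*Proof.* An element of $H$ of length less than $\operatorname{sys}(M)$ that fixes a point of $M\backslash H$ is trivial. So for $v\in N\backslash G$ and each generator or inverse generator $s$, there is a unique $c(v,s)\in H$ of length at most $L$ with $\bar f(vs)=\bar f(v)c(v,s)$. Extend $c$ to words by
$$c(v,ab)=c(v,a)\,c(va,b).$$
If $r$ is a relator of $\Gamma$ or a word $ss^{-1}$, then $c(v,r)$ fixes $\bar f(v)$ and has length at most $kL$, so it is trivial. Thus $c(v,g)$ is well defined for $g\in\Gamma$.

Write $\bar f(N)=My_0$, and let $\tilde N\le\Gamma$ be the preimage of $N$. Put
$$f(g)=y_0c(N,g),\qquad \alpha(n)=y_0c(N,n)y_0^{-1}\qquad(g\in\Gamma,\ n\in\tilde N).$$
Then $\alpha:\tilde N\to M$ is a homomorphism and $f(ng)=\alpha(n)f(g)$. By hypothesis $\alpha$ kills $P$. So we obtain an $L$-Lipschitz lift $f:G\to H$ that is equivariant for $\alpha:N\to M$. Construct $f'$ and $\alpha'$ in the same way.

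For each $x\in G$ there is $n_x\in N$ with $d(f'f(x),n_xx)\le L$. If $x,y$ are adjacent, then $d(n_xx,n_yx)\le (L+1)^2$, so $n_x=n_y$. Hence $n_x=n$ is constant. Replacing $f'$ by $n^{-1}f'$, and conjugating $\alpha'$ accordingly, we may assume that $f'f$ is within $L$ of the identity.

Similarly, $ff'$ is within $L$ of a single $m\in M$. At a point $y=f(x)$ we have $d(ff'(y),y)\le L^2$, so $d(my,y)\le L^2+L$ and $m=1$.

Finally, $d(\alpha'\alpha(n)x,nx)\le2L$ for all $n\in N$, so $\alpha'\alpha=\mathrm{id}$. Likewise $\alpha\alpha'=\mathrm{id}$. ∎

*Proof of Theorem A.* Equivariant $L$-equivalences descend to the quotients, so the condition is sufficient by Lemma 2.1(a).

Conversely, suppose the box spaces are equivalent. By Lemma 2.1, $G$ and $H$ are quasi-isometric. Finite presentability and type $FP_2$ are quasi-isometry invariants [Al].

In case 1, take $P=Q=1$. In case 2, write $G=F/R$ with $F$ free on the given generators. Choose finitely many elements of $R$ that generate the module $R/[R,R]$, and let $\Gamma$ be the group they present. Then $P$ is perfect. Choose $\Lambda$ and $Q$ in the same way. Images of perfect groups are perfect.

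In both cases, Lemma 2.2 applies to almost all the matched pairs of components. ∎

## 3. A rigid line pattern

In this section $G$ is a non-elementary hyperbolic group with no nontrivial finite normal subgroup. Let $\mathcal Q_L$ be the set of maps $f:G\to G$ that belong to an $L$-equivalence. Let $\partial^2G$ be the space of unordered pairs of distinct boundary points. We use the following standard facts; see [CDP] for background.

**(H1)** Each $f\in\mathcal Q_L$ induces a homeomorphism $\partial f$ of $\partial G$. Any sequence $f_k\in\mathcal Q_L$ with $f_k(1)=1$ has a subsequence converging pointwise to some $f\in\mathcal Q_L$. Along it, $(\partial f_k)^{\pm1}\to(\partial f)^{\pm1}$ uniformly.

**(H2)** There is $D(L)$ such that, if $f\in\mathcal Q_L$ and $\partial f=g\in G$, then $d(f(x),gx)\le D(L)$ for all $x$. This follows from the Morse lemma, because every point is a coarse centre of an ideal triangle.

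**(H3)** An element $a$ of infinite order has two fixed points $a^\pm$. The stabiliser $E(a)$ of this pair contains the stabiliser of each of the two points, and contains $\langle a\rangle$ with finite index. It acts properly discontinuously on $\partial G\setminus\{a^\pm\}$. The *pattern*
$$\mathcal A(a)=G\cdot\{a^-,a^+\}$$
is closed and discrete in $\partial^2G$. There are infinitely many patterns, and pairs belonging to different patterns are disjoint.

**(H4)** Every orbit in $\partial G$ is dense, and the fixed set of each $g\ne1$ is nowhere dense.

To see the last assertion, suppose $g$ fixes a nonempty open set $U$ pointwise, and choose $h$ with $h^-\in U$. The elements $h^ngh^{-n}$ eventually fix any given point other than $h^+$. Stabilisers of triples are finite, so one element occurs infinitely often in this sequence. It acts trivially on $\partial G$. The kernel of the action is finite and normal, so $g=1$.

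A homeomorphism *preserves* a pattern if it maps the pattern onto itself. Put
$$\nu_a=\sum_{y\in G/\langle a\rangle}\delta_{y\{a^-,a^+\}}.$$
This is $[E(a):\langle a\rangle]$ times the counting measure on $\mathcal A(a)$.

**Lemma 3.1.** *Let $a_1,\dots,a_t$, $t\ge2$, have distinct patterns, with indices read modulo $t$. Let $n_1,\dots,n_t$ be positive integers, and put $w_k=a_1^{n_1k}\cdots a_t^{n_tk}$. Then $w_k$ has infinite order for large $k$, and:*

(a) *Each $\{a_i^-,a_{i+1}^+\}$ is a limit of pairs $p_k\in\mathcal A(w_k)$. Every limit in $\partial^2G$ of such pairs is a $G$-translate of some $\{a_i^-,a_i^+\}$ or $\{a_i^-,a_{i+1}^+\}$.*

(b) *For every $\varphi\in C_c(\partial^2G)$, we have $\frac1k\nu_{w_k}(\varphi)\to\sum_in_i\nu_{a_i}(\varphi)$.*

*Proof.* Let $\Omega\subset\{1,\dots,t\}^{\mathbb Z}$ consist of the sequences in which every window of length $k_0$ has the form $i,\dots,i,i+1,\dots,i+1$, with either part possibly empty. It is compact and invariant under the shift $S$. For $u\in\Omega$, define $q_u:\mathbb Z\to G$ by $q_u(0)=1$ and $q_u(n+1)=q_u(n)a_{u(n)}$.

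Since $a_i^-\ne a_{i+1}^+$, these paths are $k_0$-local quasigeodesics, with constants independent of $k_0$. Fix $k_0$ large. By the local-to-global principle, the $q_u$ are then uniform quasigeodesics. Their pairs of endpoints $e(u)$ depend continuously on $u$, and $e(S^ju)=q_u(j)^{-1}e(u)$.

For $k\ge k_0$, the periodic sequence $u_k$ spelling $w_k$ lies in $\Omega$. So $w_k$ has infinite order and $e(u_k)=\{w_k^\pm\}$.

(a) Suitable shifts of $u_k$ converge to $\dots,i,i,i+1,i+1,\dots$, which gives the first claim. If $p_k$ converges in $\partial^2G$, the corresponding translates of $q_{u_k}$ meet a fixed ball. So $p_k=x_ke(S^{j_k}u_k)$ with $x_k$ bounded. Every subsequential limit of $S^{j_k}u_k$ changes letter at most once, which gives the second claim.

(b) Call a quasigeodesic $q:\mathbb Z\to G$ *centred* if $0$ is the least integer minimising $|q(n)|$. Exactly one shift of $q$ is centred. Define
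$$F(u)=\sum_{x\in G:\ xq_u\text{ centred}}\varphi(x\,e(u)).$$
Only elements $x$ in a fixed ball, depending on $\operatorname{supp}\varphi$, can contribute. For each such $x$, being centred depends on boundedly many letters of $u$. Hence $F$ is continuous on $\Omega$.

Suppose $u$ has period $T$, and put $w=q_u(T)$. For $y\in G$, let $j(y)$ be the shift that centres $yq_u$. Then $j(yw)=j(y)-T$. So each coset $y\langle w\rangle$ has exactly one representative with $0\le j(y)<T$. Substituting $x=yq_u(j(y))$ gives
$$\nu_w(\varphi)=\sum_{j=0}^{T-1}F(S^ju).$$
In particular, $\nu_{a_i}(\varphi)$ is the value of $F$ at the constant sequence $i$. For any fixed window, $n_ik-O(1)$ of the shifts of $u_k$ in one period are constantly $i$ on that window. Since $F$ is continuous and bounded, (b) follows. ∎

**Lemma 3.2.** *A homeomorphism $\psi$ of $\partial G$ that preserves every pattern is an element of $G$.*

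*Proof.* Call a fixed point of an infinite-order element $a$ *rational of type* $\mathcal A(a)$. By (H3) the type is well defined, and $\psi$ preserves it. We first show:

$(*)$ *If $\xi,\zeta$ are rational of different types, some $x\in G$ satisfies $\psi\xi=x\xi$ and $\psi\zeta=x\zeta$.*

Write $\xi=a_1^-$ and $\zeta=a_2^+$, and choose $a_3$ with a third pattern. Apply Lemma 3.1(a) with $t=3$. Since $\psi$ preserves each $\mathcal A(w_k)$, the pair $\psi\{\xi,\zeta\}$ is a translate of one of the six listed pairs. Only $\{a_1^-,a_2^+\}$ has the right types. This proves $(*)$.

Fix a rational point $\xi_1$. Its stabiliser $G_1$ is finite-by-$\mathbb Z$, so it has finitely many torsion elements. By (H4), there is a rational point $\xi_2$ of another type that is fixed by none of the nontrivial ones. Its stabiliser $G_2$ then satisfies $G_1\cap G_2=1$. By $(*)$, after composing $\psi$ with an element of $G$, we may assume that $\psi$ fixes $\xi_1$ and $\xi_2$.

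Let $j\in\{1,2\}$. By $(*)$, we have $\psi\zeta\in G_j\zeta$ for the dense set of rational $\zeta$ whose type differs from that of $\xi_j$. By proper discontinuity, this extends to every $\zeta$ such that $\zeta$ and $\psi\zeta$ avoid the two limit points of $G_j$.

So all but finitely many $\zeta$ satisfy $\psi\zeta=g_1\zeta=g_2\zeta$ for some $g_1\in G_1$ and $g_2\in G_2$. If $\zeta$ has trivial stabiliser, then $g_1=g_2=1$. Such points form a dense $G_\delta$, by (H4) and Baire's theorem. Hence $\psi=\mathrm{id}$. ∎

**Proposition 3.3.** *For every $L$ there is an infinite-order element $w$ with the following property: if $f\in\mathcal Q_L$ and $\partial f$ preserves $\mathcal A(w)$, then $\partial f\in G$.*

*Proof.* Let $D=D(L)$. Each $g\ne1$ acts nontrivially on $\partial G$, so it has unbounded displacement. Only finitely many $g$ have $|g|\le 2D$. We can therefore choose $R$ such that every $g\ne1$ moves some point of $B(1,R)$ by more than $2D$.

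Call $f$ *good at $x$* if it is within $D$ of some left translation $g_x$ on $B(x,R+1)$. If $f$ is good at adjacent points $x,x'$, the choice of $R$ gives $x^{-1}g_x^{-1}g_{x'}x=1$, so $g_x=g_{x'}$. Hence a map that is good everywhere has $\partial f\in G$.

Suppose the proposition fails. Then for each $w$ there is a map $f\in\mathcal Q_L$ that preserves $\mathcal A(w)$ and is not good at some $x$. Replacing it by $y\mapsto f(x)^{-1}f(xy)$, we may assume it lies in
$$\mathcal B=\{f\in\mathcal Q_L:\ f(1)=1,\ f\text{ is not good at }1\}.$$
This set is compact for pointwise convergence.

Enumerate the distinct patterns as $\mathcal A(a_1),\mathcal A(a_2),\dots$ and fix $t\ge2$. Choose $n_1,\dots,n_t$ so that the numbers $n_i[E(a_i):\langle a_i\rangle]$ are distinct. Take $w_k$ as in Lemma 3.1, and $f_k\in\mathcal B$ preserving $\mathcal A(w_k)$. Pass to a subsequence converging to some $f^{(t)}\in\mathcal B$.

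For $\varphi\in C_c(\partial^2G)$ we have $\nu_{w_k}(\varphi\circ\partial f_k)=\nu_{w_k}(\varphi)$. By (H1), the functions $\varphi\circ\partial f_k$ converge uniformly to $\varphi\circ\partial f^{(t)}$, and their supports lie in a common compact set. By Lemma 3.1(b), $\partial f^{(t)}$ preserves the measure $\sum_{i\le t}n_i\nu_{a_i}$. The mass of an atom determines its pattern, so $\partial f^{(t)}$ preserves each of $\mathcal A(a_1),\dots,\mathcal A(a_t)$.

Let $f\in\mathcal B$ be a subsequential limit of the $f^{(t)}$. Patterns are closed, so (H1), applied to the maps and their inverses, shows that $\partial f$ preserves every pattern. By Lemma 3.2 and (H2), $f$ is good at $1$. This is a contradiction. ∎

## 4. Rigid subgroups of finite index

Now let $G\in\mathcal V$. Call a finite-index normal subgroup $N$ *$L$-rigid* if every $L$-equivalence $f:G\to G$ that realises an automorphism of $N$ has $\partial f\in G$.

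**Theorem 4.1.** *For every $L$, every finite-index normal subgroup $N_0$ of $G$ contains an $L$-rigid subgroup.*

We need two published results.

**Malnormal Special Quotient Theorem** (Wise [Wi]; see also [AGM]). *Let $E$ be an almost malnormal quasiconvex subgroup of a virtually compact special hyperbolic group $G$. Then $E$ has a finite-index subgroup $\dot E$ with the following property. For every finite-index $E'\lhd E$ contained in $\dot E$, the group $G/\langle\langle E'\rangle\rangle$ is virtually compact special, and hence residually finite.*

Write $\|U\|$ for the length of a word. Let $\mathcal R$ be a set of words closed under inversion and cyclic shifts. It satisfies $C(\varepsilon,\mu,\lambda,c,\rho)$ if:

- its words are $(\lambda,c)$-quasigeodesic and have length at least $\rho$;
- whenever $U,U'$ are prefixes of $R,R'\in\mathcal R$, and words $Y,Z$ of length at most $\varepsilon$ satisfy $U'=YUZ$ and $YRY^{-1}\ne R'$ in $G$, we have $\max(\|U\|,\|U'\|)<\mu\|R\|$.

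**Greendlinger lemma** (Olshanskii [Ol, Lemma 6.6]; see also [Os, Lemma 4.4]). *Let $G$ be hyperbolic and $\lambda\in(0,1]$. For all sufficiently small $\mu>0$ and all $c\ge0$, there are $\varepsilon,\rho$ with the following property. Suppose $\mathcal R$ satisfies $C(\varepsilon,\mu,\lambda,c,\rho)$, and a geodesic word $V$ represents a nontrivial element of $\langle\langle\mathcal R\rangle\rangle$. Then $U=YV'Z$ in $G$, where $V'$ is a subword of $V$, $\|Y\|,\|Z\|\le\varepsilon$, and $U$ is a prefix of some $R\in\mathcal R$ with $\|U\|>(1-23\mu)\|R\|$.*

This is the case of one boundary section in the cited lemma, with the contiguity subdiagram read as an equation.

Take $w$ from Proposition 3.3. Passing to a power or a conjugate does not change its pattern. So we may assume that $w\in N_0$, that $\langle w\rangle\lhd E(w)$, and that $w$ is shortest in its conjugacy class. Put $K_m=\langle\langle w^m\rangle\rangle$.

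**Lemma 4.2.** *For every $\eta\in(0,1)$ there is a constant $\kappa$ such that the following holds for all large $m$. If $x\in G$ and $1\ne k\in K_m$, then any geodesic from $x$ to $kx$ passes within $\kappa$ of both $y$ and $yw^j$, for some $y\in G$ and some $j$ with $(1-\eta)m\le j\le m$.*

*Proof.* Let $W$ be a geodesic word for $w$, and let $\mathcal R_m$ consist of the cyclic shifts of $W^{\pm m}$. These words are $(\lambda,c)$-quasigeodesic, with constants independent of $m$. Choose a small $\mu$ with $23\mu\le\eta/2$, and take $\varepsilon,\rho$ from the Greendlinger lemma.

Suppose $U'=YUZ$ for prefixes $U,U'$ of $R,R'\in\mathcal R_m$, with $\|Y\|,\|Z\|\le\varepsilon$. The periodic path labelled by $R$ through $Y$ and the one labelled by $R'$ through $1$ fellow-travel along $U$ and $U'$. Both have period $\|W\|$.

If $U$ or $U'$ is longer than a constant independent of $m$, then two well-separated pairs of nearby period-start vertices differ by the same element of $G$. It follows that a positive power of $YRY^{-1}$ equals a positive power of $R'$. These two conjugates of $w^{\pm m}$ then have the same attracting and repelling points. Since $\langle w^m\rangle\lhd E(w)$, they are equal. Thus $\mathcal R_m$ satisfies $C(\varepsilon,\mu,\lambda,c,\rho)$ for large $m$.

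Apply the Greendlinger lemma to the label of the geodesic, which represents $x^{-1}kx$. Deleting fewer than $\|W\|$ letters from each end of $U$ leaves $W^{\pm j}$, with $(1-23\mu)m-2\le j\le m$. Take $\kappa=\varepsilon+\|W\|$. ∎

**Lemma 4.3.** *For all large $m$, if an $L$-equivalence $f:G\to G$ realises an automorphism $\alpha$ of $K_m$, then $\partial f$ preserves $\mathcal A(w)$.*

*Proof.* Let $\tau=\lim|w^n|/n>0$, so that $\tau|n|\le|w^n|=\tau|n|+o(|n|)$. Apply Lemma 4.2 with $\eta=\tau/(10L|w|)\le1/10$. It gives
$$d(x,kx)\ge0.9\,\tau m-2\kappa\qquad(x\in G,\ 1\ne k\in K_m).\tag{1}$$
We claim that for large $m$ and all $a,b\in\mathbb Z$,
$$k\in K_m,\quad d(kw^a,w^b)\le\tau m/4\quad\Longrightarrow\quad k\in\langle w^m\rangle.\tag{2}$$
Indeed, choose $s\in m\mathbb Z$ with $|b-s-a|\le m/2$. Then $w^{-s}k$ moves $w^a$ by at most $\tau m/4+\tau m/2+o(m)$. It is therefore trivial, by (1).

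The points $f(w^n)$, $0\le n\le m$, form a quasigeodesic from $f(1)$ to $\alpha(w^m)f(1)$, with constants depending only on $L$ and $w$. Take $y$ and $j$ from Lemma 4.2 for a geodesic with these endpoints. By the Morse lemma there are $a,b$ with
$$d(f(w^a),y)\le \kappa',\qquad d(f(w^b),yw^j)\le \kappa',$$
where $\kappa'$ is independent of $m$ and $f$.

Put $r=yw^my^{-1}\in K_m$. Since $ry=yw^m$,
$$d\big(f(\alpha^{-1}(r)w^a),f(w^b)\big)=d\big(rf(w^a),f(w^b)\big)\le2\kappa'+\eta m|w|.$$
Applying $f'$ gives, for large $m$,
$$d(\alpha^{-1}(r)w^a,w^b)\le2L\kappa'+\tau m/10+2L\le\tau m/4.$$
By (2), $r$ is a nonzero power of $\alpha(w^m)$. The fixed pair of $\alpha(w^m)$ is $\partial f\{w^\pm\}$. Therefore $\partial f\{w^\pm\}=y\{w^\pm\}$.

For $x\in G$, the map $z\mapsto f(xz)$ is also an $L$-equivalence realising an automorphism of $K_m$. Hence $\partial f(\mathcal A(w))\subseteq\mathcal A(w)$. The same argument for $f'$ gives equality. ∎

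*Proof of Theorem 4.1.* The subgroup $E(w)$ is quasiconvex and almost malnormal. By the Malnormal Special Quotient Theorem, we can choose $m$ as in Lemma 4.3 such that $G/K_m$ is residually finite. Since $K_m\le N_0$, there is a finite-index $N\lhd G$ with
$$K_m\le N\le N_0,\qquad N\cap B(1,L|w^m|)\subseteq K_m.$$

Let an $L$-equivalence $f$ realise $\alpha\in\operatorname{Aut}(N)$. For $x\in G$, the element
$$f(x)^{-1}\alpha(xw^mx^{-1})f(x)=f(x)^{-1}f(xw^m)$$
lies in $N$ and has length at most $L|w^m|$. So it lies in $K_m$. Thus $\alpha(K_m)\subseteq K_m$, and the same argument for $f'$ gives equality.

By Lemma 4.3, $\partial f$ preserves $\mathcal A(w)$. By Proposition 3.3, $\partial f\in G$. ∎

## 5. Proofs of Theorem B and Corollary C

**Lemma 5.1.** *Let $N\lhd G$ be $2L^2$-rigid, and let $M\lhd H$ have finite index. Suppose an $L$-equivalence $f:H\to G$ realises an isomorphism $\beta:M\to N$. Put $C=L^2+D(2L^2)$. Then there is a homomorphism $\theta:H\to G$ that maps $M$ isomorphically onto $N$ and satisfies*
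$$d\big(f(h),f(1)\theta(h)\big)\le C\qquad(h\in H).$$
*It has finite kernel and finite-index image, and lies in a finite set depending only on $G,H,L$.*

*Proof.* For $h\in H$, put $u_h(x)=f(hf'(x))$. The pair $(u_h,u_{h^{-1}})$ is a $2L^2$-equivalence of $G$. It realises the automorphism $n\mapsto\beta(h\beta^{-1}(n)h^{-1})$ of $N$. By rigidity, $\theta_0(h):=\partial u_h$ belongs to $G$.

The maps $u_hu_{h'}$ and $u_{hh'}$ are at bounded distance, so $\theta_0$ is a homomorphism. For $m\in M$ we have $u_m=\beta(m)ff'$, so $\theta_0$ extends $\beta$.

Put $g=f(1)$ and $\theta(h)=g^{-1}\theta_0(h)g$. Since $N$ is normal, $\theta$ maps $M$ isomorphically onto $N$. This also gives the claims about its kernel and image. By (H2),
$$d(f(h),g\theta(h))\le d(f(h),u_h(g))+d(u_h(g),\theta_0(h)g)\le L^2+D(2L^2).$$
In particular $|\theta(s)|\le L+C$ for every generator $s$ of $H$. This leaves finitely many possibilities for $\theta$. ∎

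*Proof of Theorem B.* We first show that **a filtration in which $N_i$ is $i$-rigid for every $i$ is superrigid.** Let $\Phi$ be a coarse equivalence as in the definition. By Lemma 2.1, $H$ is quasi-isometric to $G$, and so is finitely presented. By Lemmas 2.1 and 2.2, almost all the component maps of $\Phi$ lift to $L$-equivalences realising isomorphisms $M_{\sigma(i)}\to N_i$. Lemma 5.1 applies once $i\ge2L^2$, and gives the required conclusion.

(1) Using Theorem 4.1, choose inductively an $i$-rigid subgroup $N_i\le N_{i-1}\cap N_i^0$.

(2) Give the countable set of finite-index normal subgroups the discrete topology. The strictly decreasing filtrations form a $G_\delta$ subset of the space of sequences, and hence a Polish space.

For an integer $L$, let $U_L$ consist of the filtrations having a term $N_i$, $i\ge L$, that is $L$-rigid and lies in every subgroup of index at most $L$. This set is open, and it is dense by Theorem 4.1. A filtration in $\bigcap_LU_L$ has a superrigid subfiltration, and eventually enters every finite-index subgroup.

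Given a coarse equivalence onto its box space, restrict it to the components matched with that subfiltration. Superrigidity gives the required homomorphism.

Conversely, let $\theta:H\to G$ have finite kernel and finite-index image. Choose a finite-index $H_0\lhd H$ meeting the kernel trivially. Then $M_i=\theta^{-1}(N_i)\cap H_0$ is a filtration, and $\theta(M_i)=N_i$ for large $i$. The quasi-isometry $\theta$ descends to uniform quasi-isometries $H/M_i\to G/N_i$. ∎

**Lemma 5.2.** *An endomorphism $\theta$ of $G\in\mathcal V$ with finite-index image is an automorphism.*

*Proof.* Hirshon [Hi] proved that such an endomorphism of a finitely generated residually finite group is injective on some $\theta^n(G)$. This subgroup has finite index, so $\ker\theta$ is finite, and hence trivial. Lazarovich [La] proved that isomorphic finite-index subgroups of a non-elementary hyperbolic group have equal index. Hence $\theta(G)=G$. ∎

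*Proof of Corollary C.* Part 1 follows from Theorem B(2) and the Nielsen–Schreier formula.

For part 2, let $G=F_d$ and choose $\phi\in\operatorname{Aut}(G)$ of infinite order in $\operatorname{Out}(G)$. Let $\lambda_i\ge1$ be a bi-Lipschitz constant for $\phi^i$. Choose characteristic finite-index subgroups $C_i$ with trivial intersection, and $i\lambda_i^2$-rigid subgroups $N_i$, such that
$$C_i\ge N_i\ge C_{i+1},\qquad [N_i:N_{i+1}]\to\infty.$$
Both $N_i$ and $\phi^i(N_i)$ are then $i$-rigid. For $I\subseteq\mathbb N$, put $N_i^I=\phi^i(N_i)$ if $i\in I$, and $N_i^I=N_i$ otherwise. Each $(N_i^I)$ is a superrigid filtration. The isomorphism types of $N_i^I$ and $G/N_i^I$ do not depend on $I$.

Suppose the box spaces for $I$ and $J$ are equivalent. Matched components have comparable cardinalities, so $\sigma(i)=i$ for large $i$. By superrigidity and Lemma 5.2, there is a finite set $\Theta\subset\operatorname{Aut}(G)$ such that, for each large $i\in I\setminus J$, some $\theta_i\in\Theta$ satisfies $\theta_i\phi^i(N_i)=N_i$.

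For large $i$, the automorphism $\theta_i\phi^i$ is $i\lambda_i$-bi-Lipschitz. Rigidity of $N_i$ forces it to be inner. Since $\Theta$ is finite and $\phi$ has infinite order in $\operatorname{Out}(G)$, this can happen for only finitely many $i$. So $I\setminus J$ is finite, and by symmetry so is $J\setminus I$. There is a continuum of subsets of $\mathbb N$ modulo finite sets. ∎

## 6. Proof of Theorem D

In the next lemma there is no assumption on the systoles of the $M_i$.

**Lemma 6.1.** *Let $G\in\mathcal V$, and let $(N_i)$ be a filtration in which $N_i$ is $i$-rigid. Let $M_i\lhd H$ have finite index, and suppose $H/M_i$ is $L$-equivalent to $G/N_i$ for all large $i$. Then some homomorphism $\theta:H\to G$ satisfies $\theta(M_i)=N_i$ for infinitely many $i$.*

*Proof.* Pass to a subsequence along which $M_i$ converges in $\{0,1\}^H$ to a normal subgroup $M_\infty$. By Lemma 2.1(b), $V=H/M_\infty$ is quasi-isometric to $G$, and so is finitely presented. Therefore $M_\infty$ is the normal closure of a finite set, and $M_\infty\le M_i$ for large $i$.

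The subgroups $M_i/M_\infty$ of $V$ have systoles tending to infinity. Lemmas 2.2 and 5.1 give homomorphisms $V\to G$, from a fixed finite set, taking $M_i/M_\infty$ onto $N_i$. One of them occurs infinitely often. ∎

*Proof of Theorem D.* By Theorem 4.1 and Lemmas 2.1(a) and 6.1, there is a homomorphism $\pi:H\to G$ whose image $G_1$ has finite index.

Now $G_1\in\mathcal V$, and its finite quotients are components of $\Box_fH$. Almost all of them are therefore uniformly equivalent to finite quotients of $G$. Lemma 6.1 gives a homomorphism $G\to G_1$ with finite-index image. By Lemma 5.2, $G_1=G$, so $\pi$ is onto.

If $H\in\mathcal V$, then by symmetry $G$ also surjects onto $H$. Since $H$ is Hopfian, $\pi$ is an isomorphism.

Suppose instead that $\operatorname{Out}(G)$ is finite and that $K=\ker\pi$ is nontrivial. Choose a finite-index $H_0\lhd H$ that does not contain $K$. Choose a filtration of $G$ by $i$-rigid subgroups $N_i$, all inside a characteristic finite-index subgroup of $G$ contained in $\pi(H_0)$.

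Let $O_i$ be the $\operatorname{Aut}(G)$-orbit of $N_i$. Since $\operatorname{Out}(G)$ is finite, the graphs $G/N$ with $N\in O_i$ are uniformly bi-Lipschitz to $G/N_i$.

For $N\in O_i$, put $M=\pi^{-1}(N)$ and $M'=M\cap H_0$. These are distinct normal subgroups of $H$, and both have image $N$. We have $M=M'K$ and $K\cap H_0\le M'$. So $M/M'$ is represented by a fixed finite transversal of $K\cap H_0$ in $K$. The fibres of $H/M'\to H/M$ therefore have uniformly bounded diameter. Hence both graphs are uniformly quasi-isometric to $G/N_i$.

Thus $\Box_fH$ has $2|O_i|$ distinct components uniformly equivalent to $G/N_i$. For large $i$, so does $\Box_fG$. One of these is $G/N_i'$ with $N_i'\notin O_i$. By Lemma 6.1, some endomorphism of $G$ takes $N_i'$ onto $N_i$ for infinitely many $i$. By Lemma 5.2 it is an automorphism, which contradicts $N_i'\notin O_i$. ∎

## 7. Not every filtration is superrigid

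**Proposition 7.1.** *The group $F_4$ has filtrations $(N_k)$ and $(M_k)$ with isometric box spaces and the following property. Any isomorphism between finite-index subgroups of $F_4$ takes some $M_l$ onto $N_k$ for only finitely many $k$.*

*Proof.* We adapt the lamplighter example of [KV]. Let $A$ be $\mathbb Z/4$ or $(\mathbb Z/2)^2$. Map the generators of $F_4$ to the four elements $at$, $a\in A$, of $Q_k^A=A\wr\mathbb Z/2^k$, where $t$ generates $\mathbb Z/2^k$. Let $P_k^A$ be the kernel.

In the Cayley graph, $(u,j)$ has an edge to $(u',j+1)$ exactly when $u$ and $u'$ agree away from $j$. So this graph does not depend on the group structure of $A$.

Put $\Delta(P)=P^3[P,P]$. Let $N_k$ and $M_k$ be $\Delta^k(P_k^A)$ for $A=\mathbb Z/4$ and $A=(\mathbb Z/2)^2$ respectively. These are filtrations, since $\bigcap_k\Delta^k(F_4)=1$. Their quotient graphs are the same characteristic cover of the same graph, so the box spaces are isometric. The Sylow $2$-subgroups of the quotients are isomorphic to $Q_k^A$.

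Suppose an isomorphism between subgroups of index at most $C$ takes $M_l$ onto $N_k$. Passing to Sylow $2$-subgroups, some subgroup $T$ of index at most $C$ in $\mathbb Z/4\wr\mathbb Z/2^k$ embeds in $(\mathbb Z/2)^2\wr\mathbb Z/2^l$. So all commutators in $T$ have order at most $2$.

Let $B=(\mathbb Z/4)^{2^k}$ be the base group. If $2^k>C$, then $T$ contains an element $s\notin B$. The group $[B,s]$ is a free $\mathbb Z/4$-module of rank at least $2^{k-1}$. It contains $[T\cap B,s]$ with index at most $C$, and this subgroup has exponent at most $2$. Hence $C\ge2^{2^{k-1}}$, which bounds $k$. ∎

## References

- [Ag] I. Agol, *The virtual Haken conjecture*, Doc. Math. 18 (2013).
- [AGM] I. Agol, D. Groves, J. Manning, *An alternate proof of Wise's Malnormal Special Quotient Theorem*, Forum Math. Pi 4 (2016).
- [Al] J. Alonso, *Finiteness conditions on groups and quasi-isometries*, J. Pure Appl. Algebra 95 (1994).
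- [BB] M. Bestvina, N. Brady, *Morse theory and finiteness properties of groups*, Invent. Math. 129 (1997).
- [Bo] F. Bonahon, *Geodesic currents on negatively curved groups*, in *Arboreal Group Theory*, Springer, 1991.
- [CDP] M. Coornaert, T. Delzant, A. Papadopoulos, *Géométrie et théorie des groupes*, Lecture Notes in Math. 1441, Springer, 1990.
- [CM] C. Cashen, N. Macura, *Line patterns in free groups*, Geom. Topol. 15 (2011).
- [Da] K. Das, *From the geometry of box spaces to the geometry and measured couplings of groups*, arXiv:1512.08828.
- [De] T. Delabie, *Full box spaces of free groups*, arXiv:1606.09097.
- [DK] T. Delabie, A. Khukhro, *Coarse fundamental groups and box spaces*, arXiv:1701.02919.
- [FNvL] D. Fisher, T. Nguyen, W. van Limbeek, *Rigidity of warped cones and coarse geometry of expanders*, arXiv:1710.03085.
- [Hi] R. Hirshon, *Some properties of endomorphisms in residually finite groups*, J. Austral. Math. Soc. 24 (1977).
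- [KV] A. Khukhro, A. Valette, *Expanders and box spaces*, arXiv:1509.01394.
- [La] N. Lazarovich, *Finite index rigidity of hyperbolic groups*, arXiv:2302.04484.
- [MO] A. Minasyan, D. Osin, *Normal automorphisms of relatively hyperbolic groups*, Trans. Amer. Math. Soc. 362 (2010).
- [Ol] A. Yu. Olshanskii, *On residualing homomorphisms and G-subgroups of hyperbolic groups*, Internat. J. Algebra Comput. 3 (1993).
- [Os] D. Osin, *Small cancellations over relatively hyperbolic groups and embedding theorems*, Ann. of Math. 172 (2010).
- [Sc] R. Schwartz, *Symmetric patterns of geodesics and automorphisms of surface groups*, Invent. Math. 128 (1997).
- [Vi] F. Vigolo, *Discrete fundamental groups of warped cones and expanders*, arXiv:1710.04955.
- [Wi] D. Wise, *The Structure of Groups with a Quasiconvex Hierarchy*, Ann. of Math. Studies 209, Princeton, 2021.
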